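# Chaotic motion of point vortices below the highest relative equilibrium

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the reduced system of $N\ge4$ positive point vortices on a plane is chaotic on every energy level between the two highest energies of relative equilibria, provided the highest equilibrium is unique. This condition holds for almost all positive intensities when $N=4$, and for almost all nearly equal intensities when $N$ is arbitrary. The proof uses no small parameter in the vortex system and prescribes the braids traced by the vortices. The result carries over to a sphere when the moment of vorticity is close to its maximum.

## 1. Equations of motion and first integrals on a plane. The main result

Consider $N\ge4$ vortices $z_i=x_i+iy_i$ with intensities $\Gamma_i>0$. Put $z_{ij}=z_i-z_j$, $r_{ij}=|z_{ij}|$, $\Gamma=\sum\Gamma_i$ and $\kappa=\sum_{i<j}\Gamma_i\Gamma_j$. The motion is governed by
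$$
\Gamma_i\dot x_i=\frac{\partial H}{\partial y_i},\qquad \Gamma_i\dot y_i=-\frac{\partial H}{\partial x_i},\qquad H=-\frac1{4\pi}\sum_{i<j}\Gamma_i\Gamma_j\ln r_{ij}^2 .
$$
We place the conserved center of vorticity at the origin. By rescaling, we give the integral $J=\frac12\sum\Gamma_i|z_i|^2$ the value $1$. After rotations are factored out, the phase space $X$ is $\mathbb{CP}^n$, $n=N-2$, with the collision hyperplanes removed. The critical points of $H$ on $X$ are the relative equilibria. The collinear configurations form $N!/2$ *chambers*, one for each ordering up to reversal.

Borisov, Kilin and Mamaev [1] constructed canonical variables for this reduced system and for its spherical analog. Their Poincaré sections for four equal vortices on a sphere show chaos at intermediate energies. For the plane there is similar numerical evidence in [2].

The proofs of chaos known to us perturb an integrable system. Ziglin [3], Koiller and Carvalho [4], Castilla, Moauro, Negrini and Oliva [5], and Bagrets and Bagrets [6] take some intensities small or zero. Sakajo and Yagasaki [7] study symmetric motions near a vortex ring on a sphere. See [8] for a survey.

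We instead derive chaos from the symplectic topology of $X$, under the following condition.

**(U)** *The highest critical value $E_1$ of $H$ on $X$ is attained at exactly one point.*

Complex conjugation preserves $H$, so this point is collinear. Number the vortices so that its chamber is $L=(1,2,\dots,N)$, and put $A=(1,3,2,4,\dots,N)$. Let $E_2<E_1$ be the next critical value. Write $\sigma_i$ for the counterclockwise exchange of the vortices in positions $i$ and $i+1$.

**Proposition 1.1.** *Assume (U), and let $E_2<E<E_1$. There is $T>0$ such that the following holds on the level $H=E$.*

*(a) For every $k\ge1$ and every $(j_1,\dots,j_k)\in\{1,3\}^k$, there is a trajectory from $A$ to $A$, of duration at most $Tk$, that traces the braid*
$$
(\sigma_2\sigma_{j_1}^2\sigma_2)(\sigma_2\sigma_{j_2}^2\sigma_2)\cdots(\sigma_2\sigma_{j_k}^2\sigma_2)\tag{1}
$$
*in the frame turning with the segment $z_1z_N$. It extends to a periodic trajectory of the reduced system.*

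*(b) The topological entropy is at least $(\ln2)/T$.*

*(c) If $N=4$, the level contains a horseshoe and has no nonconstant real-analytic first integral.*

**Proposition 1.2.** *Outside a closed set of measure zero, condition (U) holds*

*(a) for all positive intensities, if $N=4$;*

*(b) for all intensities in a neighborhood of $(1,\dots,1)$, for any $N\ge4$.*

Thus, for almost every system of four positive vortices, no analytic integral can reduce the system of [1] further on any of these levels. Exactly equal intensities violate (U) and are not covered. For $N\ge5$ we do not know whether (U) holds for almost all positive intensities.

Deducing entropy from products in wrapped Floer theory is an idea of Alves and Meiwes [9]. We combine it with the localization theorem of Ganatra, Pardon and Shende [10]. Sections 3 and 4 adapt the description of Reeb chords near a divisor and of their lowest-energy products from [11, 12]. Fukaya categories of generic hyperplane arrangements are studied in [13].

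## 2. The reduced system on a plane

Put
$$
\alpha=\frac12\sum\Gamma_i(x_i\,dy_i-y_i\,dx_i),\qquad \lambda=\frac1\kappa\sum_{i<j}\Gamma_i\Gamma_j\,d\arg z_{ij}-\alpha .\tag{2}
$$
On $J=1$, the form $\lambda$ is invariant under rotations and vanishes on their generator, so it descends to $X$. It also vanishes on the chambers. With $\Omega=d\lambda$ and the convention $\iota_{X_K}\Omega=-dK$, the vortex vector field is $X_H$. The Liouville field $Y$ is defined by $\iota_Y\Omega=\lambda$, so $dK(Y)=\lambda(X_K)$.

A *cluster* is a set $C$ of vortices with $2\le|C|<N$. Let $z_C$ be its center of vorticity, and put
$$
J_C=\frac12\sum_{i\in C}\Gamma_i|z_i-z_C|^2,\qquad \kappa_C=\sum_{i<j\in C}\Gamma_i\Gamma_j .
$$
The field $R_C=-X_{J_C}$ rotates $C$ counterclockwise about $z_C$ at unit speed. Functions $J_C$ of nested or disjoint clusters commute. For the chain $\{1,2\}\subset\{1,2,3\}\subset\cdots$, their successive differences are the variables $q_i$ of [1]; other trees appear in [14]. From (2),
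$$
\lambda(R_C)=\frac{\kappa_C}{\kappa}-J_C+O\!\left(\frac{\operatorname{diam}C}{\operatorname{dist}(C,\text{other vortices})}\right).\tag{3}
$$

**Proposition 2.1.** *We have $Y=(2\pi/\kappa)\nabla H$ in the Fubini–Study metric. The critical set of $H$ is compact and has finitely many critical values. Each chamber contains exactly one critical point. This point is nondegenerate of index $n$, and the chamber is its unstable manifold for $Y$.*

The assertions on critical points are known; see [15]. The index argument is Conley's.

*Proof.* For horizontal vectors $v$, formula (2) gives $\lambda(v)=(2\pi/\kappa)\,dH(iv)$. This is the first assertion.

Near a collision, apply (3) to a maximal group of colliding vortices. It gives $\lambda\ne0$. Hence the critical set is compact, locally uniformly in the intensities. Since $H$ is analytic, there are finitely many critical values.

The relative equilibria, scaled so that $\sum\Gamma_i\Gamma_jr_{ij}^2=\kappa$, are the critical points of
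$$
\mathcal F=\sum_{i<j}\Gamma_i\Gamma_j\,\psi(r_{ij}^2),\qquad \psi(s)=s-1-\ln s\ge0.\tag{4}
$$
At this scale $\mathcal F=4\pi H$. On real configurations with a given ordering, modulo translations, $\mathcal F$ is proper and strictly convex. So each chamber has one critical point $z$.

Let $B(\xi)=\sum_{i<j}\Gamma_i\Gamma_j(\xi_i-\xi_j)^2/z_{ij}^2$. Along $\xi+i\eta\perp z$, the quadratic part of $4\pi H$ is
$$
B(\xi)+\kappa J(\xi)-\bigl(B(\eta)-\kappa J(\eta)\bigr).
$$
The operator of $B$ relative to $J$ is $\xi_i\mapsto2\sum_j\Gamma_j(\xi_i-\xi_j)/z_{ij}^2$, and $z$ is an eigenvector with eigenvalue $\kappa$. In terms of the gaps between neighbors, this operator has negative off-diagonal entries and $z$ is a positive vector. By the Perron–Frobenius theorem, $\kappa$ is its lowest eigenvalue and is simple. The index is therefore $n$.

Finally, $Y$ is tangent to the chamber, on which $H$ is proper with a single critical point. ∎

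For a regular value $E$, the set $W_E=\{H\le E\}$ is thus a Liouville domain. On its boundary, $X_H$ is a positive multiple of the Reeb field. A small perturbation near the noncollinear critical points makes it a Weinstein domain.

Fix $E'>E_1$. Under (U), for $E_2<E<E_1$, **the domain $W_{E'}$ is obtained from $W_E$ by attaching one handle with cocore $L$, and $A$ is a cocore of $W_E$.**

## 3. Cluster variables and an integrable model flow

We now replace the boundary of $W_{E'}$ by one whose Reeb flow can be solved explicitly.

Take a smooth function $f$ with $f'<0$ on $[0,2)$, $f(1)=1$, and $f=0$ on $[2,\infty)$. For small $\delta>0$ put
$$
\varepsilon_C=\delta^{N-|C|},\qquad G=\sum_Cf(J_C/\varepsilon_C),\qquad U=\{G\le1\}.
$$
On $U$ we have $J_C\ge\varepsilon_C$ for all $C$, so $U$ is a compact subset of $X$. Call $C$ *active* at a point of $U$ if $J_C\le2\varepsilon_C$.

The quantity $J_C$ is comparable to $(\operatorname{diam}C)^2$. If $C$ is active, every strictly larger set $C'$, including the whole system, has $J_{C'}\ge\varepsilon_C/\delta$. This has two consequences.

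- The distance from an active cluster to the other vortices is at least a constant times $\delta^{-1/2}\operatorname{diam}C$. By (3), $\lambda(R_C)>0$.
- Two active clusters are nested or disjoint. Otherwise their union would be too small.

We have
$$
X_G=\sum_C\nu_CR_C,\qquad \nu_C=-f'(J_C/\varepsilon_C)/\varepsilon_C\ge0 .
$$
Hence $dG(Y)>0$ on $\partial U$. For small $\delta$, all zeros of $Y$ lie inside $U$. So $U$ and $W_{E'}$ have the same Liouville completion.

The Reeb orbits on $\partial U$ are the orbits of $X_G$. Locally only commuting functions $J_C$ enter $G$, so every $\nu_C$ is constant along an orbit.

For a path between two collinear configurations, define its *weight* by
$$
w_{ij}=\frac1\pi\,\Delta\arg\frac{z_{ij}}{z_{1N}}\in\mathbb Z .
$$
Weights add under concatenation. Let $e_i$ have entry $1$ at the pair $\{i,i+1\}$ and $0$ elsewhere. Paths from $L$ to $L$ have even entries. Paths between $A$ and $L$ have odd $w_{23}$ and all other entries even.

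**Proposition 3.1.** *For every Reeb chord on $\partial U$ between two chambers, there are integers $m_C\ge0$, not all zero and supported on its active clusters, such that*
$$
w_{ij}=\sum_{C\ni i,j}m_C-\sum_{C\ni1,N}m_C .
$$
*In particular, $w_{ik}\ge\min(w_{ij},w_{jk})$ for distinct $i,j,k$. If one end lies in $L$, the second sum is zero.*

*Proof.* The active clusters, the single vortices and the whole system form a tree. Start from a real configuration and flow for time $t$. A vector joining the centers of two branches of a node turns through the angle $t\sum\nu_C$, summed over the active clusters containing that node.

These vectors are nonzero, and those at the root do not turn. If the final configuration is collinear, it is therefore real, and $t\nu_C=\pi m_C$ with integers $m_C\ge0$.

Each $z_{ij}$ stays at a small angle to the vector joining the branches of $i$ and $j$. Its argument therefore changes by exactly $\pi\sum_{C\ni i,j}m_C$.

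The inequality holds because the active clusters containing $j$ form a chain. On $L$, an active cluster consists of consecutive vortices, so it cannot contain both $1$ and $N$. ∎

## 4. Chaotic motion on a plane

We work over $\mathbb F_2$ and use two established tools.

**(W1) Wrapped Floer cohomology** [16, 9]. Let $K,K'$ be Lagrangian discs in a Liouville domain on which $\lambda$ vanishes. The group $HW(K,K')$ is the direct limit of filtered groups $HW^{<\ell}(K,K')$. These are generated by the Reeb chords from $K$ to $K'$ of length below $\ell$ and by interior generators. For disjoint discs there are no interior generators, and for $K=K'$ there is just the unit.

The groups split by homotopy classes of paths, and the $A_\infty$ operations $\mu^d$ compose these classes. The product maps $HW^{<\ell}\otimes HW^{<\ell'}$ to $HW^{<\ell+\ell'}$. The unfiltered structure is invariant under deformation of the domain and discs.

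**(W2) Localization** [10, §11.1; Proposition 8.15 in earlier arXiv versions]. Let a Weinstein domain $W$ be obtained from a Weinstein domain $W'$ by attaching a critical handle with cocore $L$. On twisted complexes, Viterbo restriction identifies the wrapped Fukaya category of $W'$ with the quotient of that of $W$ by $L$. Cocores of $W'$ are sent to themselves. The functors involved count discs in $W\times\mathbb C$, so they respect homotopy classes of paths in $W$.

Until further notice, $HW$ refers to $W_{E'}$, or equivalently to $U$.

**Proposition 4.1.** *Let $K,K'\in\{A,L\}$.*

*(i) If $K=L$ or $K'=L$, all weights in $HW(K,K')$ are nonnegative. The weight-zero part of $HW(L,L)$ is spanned by the unit.*

*(ii) $HW(K,K')$ vanishes in each weight $c_1e_1+c_2e_2+c_3e_3$ with $c_i\ge0$, $c_2>0$ and $c_1+c_3>0$.*

*(iii) The weight-$e_2$ parts of $HW(A,L)$ and $HW(L,A)$ are one-dimensional, with generators $\mathsf a$ and $\mathsf b$ in the class $\sigma_2$. For $i=1,2,3$, the weight-$2e_i$ part of $HW(L,L)$ is one-dimensional, with generator $\mathsf x_i$ in the class $\sigma_i^2$.*

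*(iv) $\mathsf a\circ\mathsf b=\mathsf x_2$.*

*Proof.* Parts (i) and (ii) follow from Proposition 3.1. For (ii), note that $w_{13}=w_{24}=0$, which violates its inequality.

*Part (iii).* Put $C=\{i,i+1\}$. A chord of weight $me_i$ with an end in $L$ has $m_C=m$ and all other $m_{C'}=0$. It lies in the compact set
$$
Z=\{J_C=\varepsilon_C,\quad J_{C'}\ge2\varepsilon_{C'}\text{ for }C'\ne C\},
$$
and its length is $\pi m(\kappa_C/\kappa-\varepsilon_C)$. All chords of this weight have the same length. So $HW$ in this weight equals $HW^{<\ell}$ for any larger $\ell$, and we may compute it after a small perturbation of $\partial U$.

Merge the pair $C$ into one vortex at $z_C$. Let $z'$, $H'$ and $Y'$ be the configuration, reduced Hamiltonian and Liouville field of the resulting $N-1$ vortices. Near $Z$,
$$
G=f(J_C/\varepsilon_C)+G_1(J_C,z').
$$
Replace $G$ there by $G+\eta H'$, with small $\eta>0$.

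The perturbed chords of the given weight and bounded length lie close to the old ones. Along them $J_C$ is constant, and $z'$ moves under $G_1+\eta H'$. This function is $C^2$-small near $Z$, because $f$ is flat at $2$. It is also invariant under conjugation.

At a real point, its vector field $v$ is therefore normal to the real locus. The displacement in bounded time $t$ is $t\,(v+o(|v|))$. So the trajectory can end on the real locus only if it starts at a critical point of $G_1+\eta H'$ on the merged chamber.

By (3) for the merged system, $G_1$ does not decrease along $Y'$. The function $H'$ strictly increases along $Y'$, except at its minimum $p'$ on the chamber. Thus $p'$ is the only critical point. For small $\delta$, $G_1$ vanishes near $p'$, and the Hessian $S$ of $H'$ on the chamber is positive definite.

There is consequently exactly one chord, and it is nondegenerate. On it the pair $C$ turns through $m\pi$ while $z'=p'$. This proves (iii).

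*Part (iv).* Take $C=\{2,3\}$. The chords $\mathsf a$ and $\mathsf b$ are the two halves, of equal length, of the closed orbit representing $\mathsf x_2$.

Choose a convex Hamiltonian $h(r)$ of the Liouville coordinate, with final slope slightly above this length. Let $\phi$ be its time-one map. The product counts holomorphic triangles with sides on $\phi^2(L)$, $\phi(A)$ and $L$.

All three generators are represented by a single common point $q$ of these Lagrangians, and their actions add. Every contributing triangle therefore has zero area and is constant. The linearized Cauchy–Riemann operator at the constant triangle is injective by Stokes' formula. It remains to see that its index is zero.

Near $q$, the rotation of $C$ through $\pi$ identifies $A$ with $L$. The tangent planes of $L$, $\phi(A)$ and $\phi^2(L)$ are then graphs over $T_qL$ of quadratic forms $0$, $Q$ and $2Q$, up to a relative error $O(\eta)$. The form $Q$ is a positive multiple of $h''$ in the radial direction and of $\eta S$ in the $z'$ directions. So $Q$ is positive definite.

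This is the position of a Lagrangian and two successive positive push-offs at a minimum, which gives the relation $1\cdot1=1$. The index is zero, and the triangle is counted once. ∎

**Proposition 4.2.** *Assume (U) and $E_2<E<E_1$. The algebra $HW(A,A)$ of the domain $W_E$ contains a free algebra on two generators $\mathsf y_1,\mathsf y_3$, where $\mathsf y_j$ lies in the homotopy class $\sigma_2\sigma_j^2\sigma_2$.*

*Proof.* Pass to a minimal, strictly unital model of the $A_\infty$ category of $W_{E'}$ on the objects $A$ and $L$, respecting homotopy classes [17, Chapter I]. By (W2), the required algebra is the cohomology of the quotient complex [18]
$$
HW(A,A)\ \oplus\ \bigoplus_{p\ge0}HW(L,A)\otimes HW(L,L)^{\otimes p}\otimes HW(A,L).
$$
Its differential applies some $\mu^d$ to consecutive letters of a word. The product of two words applies some $\mu^d$ to consecutive letters across their junction.

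Consider the words
$$
[\mathsf b\,|\,\mathsf x_{j_k}|\,\mathsf x_2\,|\,\mathsf x_{j_{k-1}}|\cdots|\,\mathsf x_2\,|\,\mathsf x_{j_1}|\,\mathsf a],\qquad j_s\in\{1,3\}.\tag{5}
$$
Every string of two or more consecutive letters has a weight excluded by (ii). So these words are cocycles.

Put $\mathsf y_j=[\mathsf b|\mathsf x_j|\mathsf a]$. In a product of words (5), property (ii) kills every term except the one containing $\mu^2(\mathsf a,\mathsf b)=\mathsf x_2$. Hence (5) equals $\mathsf y_{j_k}\cdots\mathsf y_{j_1}$.

Suppose a word (5) occurs in the differential of another word. Then one of its letters is an output of $\mu^d$, $d\ge2$, with every intermediate object equal to $L$. The weights of the inputs are nonnegative, and those in $HW(L,L)$ are even. They add up to $e_2$ or to some $2e_i$. So all inputs but one are units.

By strict unitality, the other word is (5) with one unit inserted between two letters. This unit can be absorbed by either neighbor, and the two contributions cancel.

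The coefficient of each word (5) thus vanishes on all coboundaries. These words are linearly independent in cohomology. ∎

*Proof of Proposition 1.1.* Choose $\ell$ so that both $\mathsf y_j$ come from $HW^{<\ell}$. The nonzero product $\mathsf y_{j_k}\cdots\mathsf y_{j_1}$ comes from $HW^{<k\ell}$ and has the nontrivial class (1). So $\partial W_E$ carries a Reeb chord in this class of length at most $k\ell$.

As a vortex trajectory, this chord lasts at most $Tk$, where
$$
T=\ell\Big/\min_{H=E}\lambda(X_H).
$$
Conjugation reverses time and fixes both endpoints, so the trajectory is periodic. This proves (a).

The $2^k$ braids (1) are distinct. Indeed, two positive words represent the same braid only if the braid relations connect them through positive words [19], and no such relation applies to (1). They remain distinct in $\pi_1(X)$, the pure braid group modulo full twists, because strands $1$ and $N$ have linking number zero in all of them.

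Sufficiently close paths on the compact level, with ends in $A$, are homotopic relative to $A$. Fix a small $t_0>0$. At least $2^k/(1+Tk/t_0)$ of our trajectories have durations within $t_0$ of each other. Their initial points are separated over the time interval $[0,Tk]$ by a distance independent of $k$. This proves (b).

For $N=4$, the level is a compact three-manifold without equilibria. It is connected, since it bounds a connected four-dimensional Weinstein domain. Positive entropy gives a horseshoe [20], and a horseshoe excludes nonconstant analytic integrals [21]. ∎

**Remark.** Positivity of the entropy also follows from the freeness in Proposition 4.2 alone, without homotopy classes. Theorem 1.7 of [9] gives positive entropy for every Reeb flow on the boundary when the algebra $HW$ of a Lagrangian disc has exponential algebraic growth.

## 5. Chaotic motion on a sphere

For vortices $\mathbf r_i$ on the unit sphere, the Hamiltonian and the moment of vorticity are
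$$
H_S=-\frac1{4\pi}\sum_{i<j}\Gamma_i\Gamma_j\ln|\mathbf r_i-\mathbf r_j|^2,\qquad \mathbf F=\sum\Gamma_i\mathbf r_i .
$$

**Proposition 5.1.** *Assume (U), and let $\mathcal E\subset(E_2,E_1)$ be compact. For all sufficiently small $\epsilon>0$ and all $E\in\mathcal E$, the conclusions of Proposition 1.1 hold for the reduced spherical system on the level*
$$
|\mathbf F|=\Gamma-\epsilon^2,\qquad H_S=E-\frac{\kappa}{2\pi}\ln\epsilon .
$$
*The braids are read in the projection along $\mathbf F$.*

*Proof.* Make $\mathbf F$ vertical and write $\mathbf r_i=(\epsilon z_i,\sqrt{1-\epsilon^2|z_i|^2})$. Put $s_i=\epsilon^{-2}\bigl(1-\sqrt{1-\epsilon^2|z_i|^2}\bigr)$. The momentum level becomes
$$
\sum\Gamma_iz_i=0,\qquad\sum\Gamma_is_i=1 .
$$
Radial projection identifies its collision-free quotient with $X$.

In (2), replace $\alpha$ by $\sum\Gamma_is_i\,d\arg z_i$. The resulting form $\lambda_\epsilon$ descends to $X$ and vanishes on the chambers. Its differential is $\epsilon^{-2}$ times the reduced spherical symplectic form, with the sign convention of Section 2.

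Put $H_\epsilon=H_S+(\kappa/2\pi)\ln\epsilon$. As $\epsilon\to0$, we have $\lambda_\epsilon\to\lambda$ and $H_\epsilon\to H$ smoothly on compact sets, and $H_\epsilon-H\to0$ uniformly on $X$.

Thus $\{H_\epsilon\le E\}$ is a Liouville deformation of $W_E$ containing the disc $A$. Proposition 4.2 persists by (W1), and the proof of Proposition 1.1 applies unchanged. ∎

## 6. The highest relative equilibrium of nearly identical vortices

Let $\mathcal F_\tau$ be the minimum of (4) over real configurations with ordering $\tau$.

**Proposition 6.1.** *Outside a closed set of intensities of measure zero, the $N!/2$ collinear equilibria have distinct energies.*

*Proof.* Each $\mathcal F_\tau$ is analytic in the positive intensities. It suffices to show that $\mathcal F_\tau\not\equiv\mathcal F_{\tau'}$ for different chambers.

Some triple has different middle vortices in $\tau$ and $\tau'$. Let all other intensities tend to zero. Give the $\tau$-middle vortex intensity $t$ and the other two intensity $1$. As $t\to0$,
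$$
\frac{\mathcal F_\tau}{t}\to\min_{0<x<1}\bigl[\psi(x^2)+\psi((1-x)^2)\bigr]=4\ln2-\frac32,
$$
$$
\frac{\mathcal F_{\tau'}}{t}\to\min_{x>0}\bigl[\psi(x^2)+\psi((1+x)^2)\bigr]=1 .
$$
The limits differ. ∎

To prove Proposition 1.2, it remains to show that the highest equilibria are collinear. We use Melnikov's curvature identity [22], in which $\rho_{ijk}$ is the circumradius of a triple:
$$
\Phi:=\sum_i\Gamma_i\Bigl|\sum_{j\ne i}\frac{\Gamma_j}{z_{ij}}\Bigr|^2=\sum_{i<j}\frac{\Gamma_i\Gamma_j(\Gamma_i+\Gamma_j)}{r_{ij}^2}+\sum_{i<j<k}\frac{\Gamma_i\Gamma_j\Gamma_k}{\rho_{ijk}^2}.\tag{6}
$$
At a critical point of (4), $\sum_j\Gamma_j/\bar z_{ij}=\Gamma z_i$, and hence $\Phi=\Gamma\kappa$.

**Proposition 6.2.** *For identical vortices, every noncollinear relative equilibrium has lower energy than the collinear ones.*

*Proof.* Take $\Gamma_i=1$, and define an operator on $\mathbb C^N$ by
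$$
(Dv)_i=\sum_{j\ne i}\frac{v_i-v_j}{z_{ij}} .
$$
By (6), its squared Hilbert–Schmidt norm satisfies
$$
\|D\|^2=\Phi+\sum_{i\ne j}r_{ij}^{-2}\le2\Phi,
$$
strictly for a noncollinear configuration.

Identify $\mathbb C^N$ with the polynomials of degree below $N$ by evaluation at the $z_i$. Then $Dz^k=(N-k)z^{k-1}+$ lower terms. Let $P_k$ be the monic orthogonal polynomials, and put $b_k=\|P_k\|/\|P_{k-1}\|$. We obtain
$$
\sum_{k=1}^{N-1}\frac{(N-k)^2}{b_k^2}\le\|D\|^2,\qquad \prod_{i<j}r_{ij}^2=\prod_{k=0}^{N-1}\|P_k\|^2=N^N\prod_{k=1}^{N-1}b_k^{2(N-k)} .
$$
The arithmetic–geometric mean inequality with weights $N-k$ gives
$$
\Phi^\kappa\prod_{i<j}r_{ij}^2\ \ge\ (\kappa/2)^\kappa\prod_{m=1}^Nm^m ,
$$
strictly in the noncollinear case.

The collinear equilibria are the zeros of the Hermite polynomial, up to scale. These zeros have $\Phi=\kappa$ and $\prod r_{ij}^2=2^{-\kappa}\prod m^m$ [23, §§6.7, 6.71], so they give equality. All relative equilibria of the same scale have the same $\Phi$, and the claim follows. ∎

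The critical sets are locally uniformly compact, and the collinear equilibria are nondegenerate. So the highest equilibria remain collinear for nearby intensities. With Proposition 6.1, this proves Proposition 1.2(b).

## 7. The highest relative equilibrium of four vortices

**Proposition 7.1.** *For four vortices with arbitrary positive intensities, every noncollinear relative equilibrium has lower energy than some collinear one.*

With Proposition 6.1, this proves Proposition 1.2(a).

*Proof.* Let $z$ be a noncollinear critical point of (4).

**1. Dziobek's relations.** The symmetric matrix with off-diagonal entries $\Gamma_i\Gamma_j(1-r_{ij}^{-2})$ and zero row sums annihilates $1$, $\operatorname{Re}z$ and $\operatorname{Im}z$. So it equals $\mu\,d\otimes d$, where $d$ is the affine dependence of the four points.

We have $\mu\ne0$, since four planar points cannot be mutually equidistant. Also $d_l\ne0$, since otherwise three collinear points would lie on the unit circle about $z_l$.

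If $\mu<0$, either a convex quadrilateral would have both diagonals shorter than all its sides, or an interior point would be farther from each vertex of a triangle than the length of any side. Both are impossible. Therefore
$$
r_{ij}^{-2}=1-u_iu_j,\tag{7}
$$
where the $u_i$ are nonzero and have the signs of the $d_i$.

**2. Comparison with an ordering.** Let $x$ be a real configuration with ordering $\tau$. In $\mathcal F(x)$, use
$$
-\ln(x_i-x_j)^2\ge-\ln r_{ij}^2-2\bigl(|x_i-x_j|/r_{ij}-1\bigr).
$$
Minimizing the resulting quadratic function of $x$ gives
$$
\mathcal F_\tau-\mathcal F(z)\ge\frac{\Phi-\Phi_\tau}{\Gamma},\qquad \Phi_\tau=\sum_i\Gamma_i\Bigl(\sum_{j\ne i}\frac{\Gamma_j\operatorname{sgn}(x_i-x_j)}{r_{ij}}\Bigr)^2 .
$$
Expand $\Phi_\tau$ and use (6). The pair terms cancel. A triple with $j$ in the middle of the ordering contributes $\Gamma_i\Gamma_j\Gamma_k$ times
$$
\frac1{\rho_{ijk}^2}-\frac{2(r_{ij}+r_{jk}-r_{ik})}{r_{ij}r_{jk}r_{ik}}=\frac{\chi}{\rho_{ijk}^2},\qquad \chi=1-\frac1{1+\cos\theta'+\cos\theta''-\cos\theta}.
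$$
Here $\theta$ is the angle of the triangle at $j$, and $\theta',\theta''$ are its other angles. The last denominator is positive.

It is enough to choose $\tau$ at random so that every triangle has nonnegative mean $\chi$ and one has positive mean. Let $\beta$ be the largest angle of a triangle. We use four rules.

- **(R1)** If $\theta=\beta$, then $\chi>0$.
- **(R2)** If $\theta$ is the second largest angle, then $\chi\ge\cos\beta/(1+\cos\beta)$. This is nonnegative when $\beta\le90^\circ$.
- **(R3)** Let $\beta>90^\circ$. Suppose $\theta$ is the second largest angle with probability at most $\cot^2(\beta/2)$, and equals $\beta$ otherwise. Then the mean of $\chi$ is positive.
- **(R4)** If the triangle is acute and $\theta>45^\circ$, then $\chi>0$.

Rules (R1) and (R2) follow from the monotonicity of the cosine. For (R4), use $\cos\theta'+\cos\theta''\ge\sin\theta>\cos\theta$.

For (R3), put $c=-\cos\beta$. When $\theta=\beta$, we have $\cos\theta'+\cos\theta''>1+c$, so $\chi>(1+2c)/(2+2c)$. Since $\cot^2(\beta/2)=(1-c)/(1+c)$, the mean exceeds
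$$
\frac{2c}{1+c}\cdot\frac{1+2c}{2+2c}-\frac{1-c}{1+c}\cdot\frac{c}{1-c}=\frac{c^2}{(1+c)^2}.
$$

We also use that the angle opposite the longest side of a triangle increases with that side and decreases with each of the other two.

**3. Concave configurations.** Label the interior point $0$, and arrange that $u_1\ge u_2\ge u_3>0>u_0$. By (7),
$$
r_{01}\le r_{02}\le r_{03}<1<r_{23}\le r_{13}\le r_{12}.
$$
Let $\gamma_k$ be the angle at $0$ in the inner triangle omitting $k$. It is the largest angle of that triangle, and $\gamma_1\le\gamma_2\le\gamma_3$.

The angles of the outer triangle satisfy $\theta_1\le\theta_2\le\theta_3$. Comparing the base angles of the inner triangles gives $\theta_3\le\gamma_3/2<90^\circ$ and $\theta_1\ge\gamma_1/2$.

For $\{i,j,k\}=\{1,2,3\}$ with $i<j$, let $\tau_k=(k,0,i,j)$. In this ordering, the triangle $0ij$ has its second largest angle in the middle. The other two inner triangles satisfy (R1).

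If $\gamma_1\le90^\circ$, take $\tau_1$ and apply (R1) and (R2).

Otherwise all $\gamma_k$ are obtuse, and the outer triangle satisfies (R4). The angles $\gamma_k/2$ add up to $180^\circ$, so
$$
\sum_k\cot^2(\gamma_k/2)\ge\sum_{k<l}\cot(\gamma_k/2)\cot(\gamma_l/2)=1 .
$$
We can therefore choose each $\tau_k$ with probability at most $\cot^2(\gamma_k/2)$ and apply (R3).

**4. Convex configurations.** Label the vertices cyclically so that $|u_1|\le|u_3|$ and $|u_4|\le|u_2|$. By (7), the diagonals exceed $1$, the sides are below $1$, and
$$
r_{23}\le r_{12},\,r_{34}\le r_{14},\qquad \frac{r_{14}}{r_{34}}\le\frac{r_{12}}{r_{23}}.\tag{8}
$$
Let $T_i$ be the triangle formed by vertex $i$ and its two neighbors. Its largest angle is the interior angle $\beta_i>60^\circ$. By (8), $\beta_1\le\beta_3$ and $\beta_4\le\beta_2$.

In the ordering $\tau=(1,2,3,4)$, the triangles $T_2,T_3$ satisfy (R1), while $T_1,T_4$ have their second largest angles in the middle. If $\beta_1,\beta_4\le90^\circ$, we are done by (R2).

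By symmetry, we may now assume $\beta_1>90^\circ$. Then $\beta_3>90^\circ$ and $\beta_4<90^\circ$.

In the ordering $\tau'=(2,3,1,4)$, the triangles $T_1,T_3$ satisfy (R1), and $T_2$ has its second largest angle in the middle. The middle angle of the acute triangle $T_4$ is $\angle314$. We have
$$
\cot\angle314=\frac{r_{14}/r_{34}-\cos\beta_4}{\sin\beta_4},\qquad \cot\angle312=\frac{r_{12}/r_{23}-\cos\beta_2}{\sin\beta_2}.
$$
The function $(s-\cos\beta)/\sin\beta$ increases in $s$, and it increases in $\beta$ when $s\cos\beta<1$. The latter condition holds at $(r_{14}/r_{34},\beta_4)$ because $T_4$ is acute. Hence (8) gives $\angle314\ge\angle312$. So $\angle314\ge\beta_1/2>45^\circ$, and $T_4$ satisfies (R4).

If $\beta_2\le90^\circ$, take $\tau'$.

Otherwise, $\beta_3>90^\circ$ and $\beta_4>60^\circ$ give $\beta_1+\beta_2<210^\circ$. By convexity,
$$
\cot^2(\beta_1/2)+\cot^2(\beta_2/2)>2\cot^2 52.5^\circ>1 .
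$$
Choose $\tau$ with probability at most $\cot^2(\beta_1/2)$ and $\tau'$ with probability at most $\cot^2(\beta_2/2)$. Rule (R3) applies to $T_1$ and $T_2$. The triangles $T_3$ and $T_4$ have $\chi\ge0$ in both orderings. ∎
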